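\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
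\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Bers boundaries of algebraic correspondences]{Matings, rigidity, and the classification\\ of Bers boundary correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luo, Mj and Mukherjee proved that the algebraic correspondences mating a fixed polynomial in the principal hyperbolic component with the Fuchsian groups of a punctured sphere form a pre-compact family. We determine its closure. Every correspondence in the closure is a mating of the polynomial with a unique group in the classical Bers compactification, and every such group occurs exactly once. The limit sets are locally connected and carry no invariant line fields. For the four times punctured sphere the bijection is a homeomorphism, so the boundary is a Jordan curve. The main step is an a priori bound for a surgery that collapses the horodisks of a quasi-Fuchsian group to slits.
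\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1929 Fatou proposed algebraic correspondences as a common setting for rational maps and Kleinian groups \cite{Fat29}. Bullett and Penrose found correspondences that act like a polynomial on one part of the sphere and like the modular group on another \cite{BP94}. Mj and Mukherjee later built such matings for all Fuchsian punctured sphere groups \cite{MM25}.

Fix $d\geq3$ and a polynomial $P$ in the principal hyperbolic component $\cH_{2d-1}$. As the group ranges over the Teichm\"uller space of the sphere with $d+1$ punctures, its matings with $P$ form the \emph{Bers slice} $\fB(P)$. Luo, Mj and Mukherjee proved that $\fB(P)$ is pre-compact, and that for $d=3$ the closures obtained from different $P$ are naturally homeomorphic \cite[Theorems A and C]{LMM25}. They asked what the boundary points are.

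\subsection*{Boundary correspondences as matings}
Let $\cB$ be the classical Bers slice of the same Teichm\"uller space. Groups and correspondences are marked throughout (see \S\ref{sec:prelim}).

\begin{thmx}\label{A}
Every $\fC\in\overline{\fB(P)}$ is a mating of $P$ with a unique group $\sigma_P(\fC)\in\overline{\cB}$. The map $\sigma_P:\overline{\fB(P)}\to\overline{\cB}$ is a bijection.
\end{thmx}
\noindent(See Definition~\ref{def:mating} and Theorems~\ref{thm:exist} and~\ref{thm:unique}.)

By the Ending Lamination Theorem \cite{Min10,BCM12}, boundary correspondences are therefore classified by the end invariants of their groups. This answers Questions 1.1(2) and 1.2(2) of \cite{LMM25}. The next result, together with Theorem~\ref{A}, answers parts (3) and (4) of Question 1.2.

\begin{thmx}\label{B}
The limit set of every $\fC\in\overline{\fB(P)}$ is locally connected and supports no invariant measurable line field.
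\end{thmx}

\subsection*{Comparison of compactifications}
The last two theorems settle the two questions that close \cite[\S8]{LMM25}. Taken together for $d=3$, they contain Theorem C of that paper.

\begin{thmx}\label{C}
Both $\sigma_P$ and $\sigma_P^{-1}$ are continuous at the points whose group is quasi-Fuchsian, totally degenerate, or a maximal cusp. For $d=3$, the map $\sigma_P$ is a homeomorphism and $\partial\fB(P)$ is a Jordan curve.
\end{thmx}

\begin{thmx}\label{D}
For all $d\geq 3$ and $P_1,P_2\in\cH_{2d-1}$, the bijection $\sigma_{P_2}^{-1}\circ\sigma_{P_1}$ takes each correspondence in $\overline{\fB(P_1)}$ to a hybrid conjugate correspondence in $\overline{\fB(P_2)}$.
\end{thmx}

\subsection{Comments on the proofs}
A correspondence in $\fB(P)$ can be obtained from a quasi-Fuchsian group by \emph{zipping}: in one invariant component, delete a horodisk at every parabolic point and fold its boundary in half. This surgery is not quasiconformal, and the centers of the folds are not invariant under the group. We need to control it uniformly over $\cB$.

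In \S\ref{sec:winding} we show that, as seen from any point of the convex hull, the centers agree with an equivariant choice up to bounded error. In \S\ref{sec:zip} we approximate zipping by quasiconformal maps and run a continuity argument. If their distortion is bounded at all scales, then a geometric limit at a thick point is a quasiconformal conjugacy, hence M\"obius. A covering argument then improves the assumed bound. The resulting estimates give the matings in \S\ref{sec:matings} and their uniqueness in \S\ref{sec:rigidity}.

\subsection{Connections with related work}
The closest result is \cite[Theorem D]{LMM26}. For a large class of cocompact lattices, it produces transcendental matings of polynomials with all Bers boundary groups, by quasiconformal surgery. Its authors expect, but do not prove, that these exhaust the boundary. For punctured spheres that surgery is unavailable, and a treatment of the geometrically finite case is announced in \cite{LMM25}. Pinching of correspondences appears in \cite{BH07}. The analog of Theorem~\ref{A} for ideal polygon reflection groups, where all boundary points are geometrically finite, is in \cite{LaMM22}. We know of no earlier algebraic mating with a degenerate group.

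Several ideas are borrowed. Theorem~\ref{thm:winding} is modeled on the bounded geodesic image theorem \cite{MaMi00}. Its proof uses a variant of Mj's ladders \cite{Mj14} and a summation in the manner of Floyd and McMullen \cite{Flo80,McM01}. Line fields are excluded by McMullen's blow-up argument \cite[Chapter 2]{McM96}, which descends from \cite{Sul81}. Lemma~\ref{lem:Z} is the lifting argument of Douady and Hubbard \cite{DH85}.

\subsection{Open questions}
We do not decide whether $\sigma_P$ is continuous everywhere when $d\geq4$. In view of \cite{KT90} and \cite[Conjecture 8.1]{LMM25}, we expect that it is not. We also do not prove that the limit sets have zero area.

\subsection*{Notation}
$\D^*=\{|z|>1\}\cup\{\infty\}$, $\eta(z)=1/z$, and $\D(z,r)$ is a metric disk. For $x\in\Hyp^3$, $d_x$ is the visual metric on $\CC$. In \S\S\ref{sec:winding}--\ref{sec:zip}, constants depend only on $d$ and the parameters shown, and \emph{bounded} means bounded by such a constant.

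\section{Bers slices of groups and of correspondences}\label{sec:prelim}

\subsection{The classical slice}
Let $\Pi\subset\D^*$ be the ideal polygon with vertices at the $2d$-th roots of unity. Reflection in a side, followed by complex conjugation, pairs that side with its conjugate. These $2d$ maps form a set $\mathscr G$ generating a Fuchsian group $\Gamma$, and $X=\D^*/\Gamma$ is a sphere with $d+1$ punctures. The translates of $\Pi$ are \emph{tiles}, and their vertices are \emph{cusps}. The Bowen--Series map $A$ acts behind each side of $\Pi$ by the corresponding element of $\mathscr G$.

Let $\overline{\cB}$ be the compact space of univalent maps $f(z)=z+O(1/z)$ on $\D^*$ for which $G=f\Gamma f^{-1}$ consists of M\"obius maps. We denote a point by $G$, and identify $G$ with $\Gamma$. The quasi-Fuchsian points form $\cB$. Put
$$
\Omega_G=f(\D^*),\qquad K_G=\CC-\Omega_G,\qquad \Lambda_G=\partial\Omega_G.
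$$
We use the following known facts.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item Every $G\in\overline{\cB}$ is a strong limit of groups $G_n\in\cB$. For such a sequence $\Lambda_{G_n}\to\Lambda_G$, and each compact subset of $\Int K_G$ lies in $K_{G_n}$ for large $n$.
\item The map $f$ extends continuously to the circle \cite{Mj14,Mj17}. The components of $\Int K_G$ are Jordan domains. They form finitely many orbits and have quotients of finite type \cite{Ber70,Mas70}.
\item An orientation-preserving homeomorphism of $\CC$ that conjugates two of these groups, and is conformal on the domain of discontinuity, is M\"obius \cite[Rigidity Theorem]{BCM12}.
\end{enumerate}
Fact (K1) is assembled as follows. By the density theorem \cite{BCM12} and by \cite{BBES03}, $G$ is a strong limit of geometrically finite groups. These are strong limits of quasi-Fuchsian groups \cite{Abi75}. Limit sets of strongly convergent surface groups converge \cite{KT90,McM96}, so the conformal structures on the invariant side tend to $X$. Deformations with dilatation tending to $1$ then move the sequence into $\cB$.

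\subsection{The slice of correspondences}
Let $B$ be the Blaschke product on $\D^*$, fixing $\infty$ and $1$, that models $P$ on its bounded Fatou component. The point $1$ corresponds to the landing point of the zero ray. Let $h$ be the orientation-preserving circle homeomorphism that conjugates $A$ to $B$ and fixes $1$. A rational map $R$ of degree $2d$ defines the correspondence
$$
\fC=\Big\{(x,y):\frac{R(x)-R(\eta y)}{x-\eta y}=0\Big\}.
$$
We recall the following from \cite{MM25} and \cite[\S\S3, 7, 8.1]{LMM25}. Each $G\in\cB$ determines a mating $\fC_G$ of $P$ with the Fuchsian model of $G|_{\Int K_G}$. Normalize its map $R$ as in \cite[\S7.1]{LMM25}, which marks the fixed point $1$ of $\eta$. The normalized maps form a pre-compact set $\fB(P)$ of rational maps of degree $2d$.

For each $R\in\overline{\fB(P)}$ there is a conformal map $\phi(z)=z+O(1/z)$ from $\D^*$ onto a domain $\Delta$ with these properties: $R^{-1}(\Delta)=U\sqcup\eta(U)$, the map $R:U\to\Delta$ is conformal, and
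$$
R\circ\eta\circ(R|_U)^{-1}=\phi\circ B\circ\phi^{-1}.
$$
The maps $R$ and $\phi$ determine each other continuously. Put $K_\fC=\CC-\Delta$ and $\Lambda_\fC=\partial\Delta$. Their preimages under $R$ are the filled limit set and the limit set of $\fC$.

\begin{defn}\label{def:mating}
The correspondence $\fC$ is a \emph{mating} of $P$ with $G\in\overline{\cB}$ if there is a homeomorphism $\Phi:K_G\to K_\fC$, conformal on the interior, such that:
\begin{enumerate}[(i)]
\item $\phi$ extends continuously to the circle, where $\phi\circ h=\Phi\circ f$;
\item for $u\in K_\fC$, the set $R\eta R^{-1}(u)$ equals $\{\Phi g\Phi^{-1}(u):g\in\mathscr G\}$.
\end{enumerate}
\end{defn}

So $\fC$ carries the dynamics of $P$ over $\Delta$ and that of $G$ over $K_\fC$. For $G\in\cB$, the conformal mating construction supplies such a map $\Phi_G$ for $\fC_G$. Indeed, (i) is the welding condition, and the maps in (ii) are $2d$ distinct analytic continuations of branches of $R\eta R^{-1}$. In this case $\Lambda_{\fC}$ is a conformally removable Jordan curve \cite[\S5]{LMMN25}. The critical values of $R$ are the images under $\phi$ of the critical values of $B$ in $\D^*$ and of the $2d$ points $h(p)$, where $p$ is a vertex of $\Pi$.

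\subsection{A criterion for quasiconformality}
A set has \emph{eccentricity} at most $\kappa$ if it lies between two concentric disks whose radii have ratio $\kappa$. We use the following case of the main theorem of \cite{Nta}.

\begin{theorem}[Ntalampekos]\label{thm:N}
Let $\varphi$ be an orientation-preserving homeomorphism of $\CC$. Suppose that every point outside a countable set has arbitrarily small open neighborhoods $V$ such that $V$ and $\varphi(V)$ have eccentricity at most a fixed $\kappa$. Then $\varphi$ is quasiconformal.
\end{theorem}

\section{Winding around cusps}\label{sec:winding}

In this section $G\in\cB$, and we identify $\overline{\D^*}$ with $\overline{\Omega_G}$ through $f$. For a cusp $q$, let $T_q$ generate its stabilizer. Let $\zeta_q$ map $\D^*$ conformally onto the upper half-plane and conjugate $T_q$ to $\zeta\mapsto\zeta+1$. Put $\pi_q=\re\zeta_q$. Near $q$, the tiles with vertex $q$ are vertical strips of equal width, at most $1$. Let $s_q\in\R$ be the midpoint of the strip nearest to $\Pi$ in the tree dual to the tiling.

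Let $\cN\subset\Hyp^3$ be the closed $1$-neighborhood of the convex hull of $\Lambda_G$. Let $x_0$ be the center of the ideal triangle spanned by three chosen vertices of $\Pi$. It depends continuously on $G\in\overline{\cB}$. Hence $\mathscr G$ moves it a bounded distance, and the injectivity radius at $x_0$ is bounded below.

\subsection{The model manifold}
The Bilipschitz Model Theorem \cite[\S8]{Min10}, \cite[\S2.7]{BCM12} concerns the augmented convex core $M$, which contains $\cN/G$. It says that $M$ is uniformly bilipschitz to a union of \emph{blocks} and \emph{tubes} in $X\times\R$ with the following properties.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item Each tube surrounds a simple closed curve or a puncture of $X$. A tube either has bounded diameter or is \emph{thin}, that is, a Margulis tube or cusp neighborhood of $\Hyp^3/G$. Peripheral tubes are thin. Outside the thin tubes the injectivity radius is bounded below. The boundary of a tube is a string of annuli of definite width, each lying on a block. Each block carries boundedly many annuli.
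\item An internal block is $Y\times[-1,1]$, for a four-holed sphere $Y\subset X$, with an upper and a lower trench removed along two curves that meet twice. All internal blocks are isometric. The trenches belong to tubes, and no tube contains two upper trenches. There are also a top and a bottom block. They are thickenings of the two conformal boundary surfaces, the top one being $X$, with trenches along pants decompositions of bounded length. They have bounded geometry apart from flat annuli along tubes.
\item Blocks are glued along the pairs of pants bordering their trenches, which have bounded geometry. The blocks can be ordered from bottom to top, compatibly with the gluings, so that each initial segment is glued to the rest along at most $d-1$ pairs of pants.
\end{enumerate}
The lifts of the thin tubes are the \emph{thin components}. They are convex, and the one at a cusp $q$ is an open horoball $\bH_q$. A point of $\cN$ outside them is \emph{thick}. We choose the Margulis constant so small that $x_0$ is thick. The model also gives a constant $b_0$ such that
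\begin{equation}\label{eq:inj}
\text{each point of $\cN$ is moved at most $b_0$ by some $g\in G-\{1\}$.}
\end{equation}
By (K1), the same holds on the convex hull of every group in $\overline{\cB}$.

\subsection{Winding functions}
The \emph{leaf} of a lifted tube is the geodesic of $\D^*$, or the cusp, with the same stabilizer. For $x\in\bH_p$ put $\xi(x)=p$. Any other $x\in\cN$ is at bounded distance from a non-peripheral lifted tube. Let $\xi(x)$ be an endpoint of the leaf of a nearest one. We make these choices equivariantly, and define
$$
w_q(x)=\pi_q(\xi(x)),\qquad x\in\cN-\bH_q.
$$

A \emph{seam} is a lift of an essential simple arc in a gluing pair of pants, drawn with bounded length. Two lifted tubes are \emph{linked} if a seam joins them, or if they contain crossing lifts of the two trenches of an internal block.

In each gluing pair of pants, the non-peripheral cuffs and the seams between them fill. The two trenches of an internal block fill $Y$. So (M1)--(M3) give the following.
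\begin{itemize}
\item[$(\dagger)$] Suppose that a path in $\cN$ has length at most $b$ outside the thin components. Then the tubes defining $\xi$ at its ends are joined by a chain of at most $C(b)$ links, each within distance $C(b)$ of the path. The chain includes $\bH_p$ only if the path meets $\bH_p$.
\end{itemize}

\begin{lem}\label{lem:lip}
Suppose that $x,y\in\cN-\bH_q$ are joined by a path in $\cN$ whose length outside the thin components other than $\bH_q$ is at most $b$. Then $|w_q(x)-w_q(y)|\leq C(b)$. Moreover, $|w_q(x_0)-s_q|\leq C$ for every cusp $q$.
\end{lem}
\begin{proof}
A lift of a simple geodesic that does not end at $q$ cannot cross its image under $T_q$. So its image under $\pi_q$ has diameter at most $1$. Two leaves joined by a seam are also joined by a simple geodesic spiraling towards them. Hence $\pi_q$ varies by at most $3$ across any link that does not involve $\bH_q$. Push the path out of $\bH_q$, at bounded cost, and apply $(\dagger)$.

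For the last claim, choose $g\in\mathscr G$ so that $\xi(x_0)$ and $g\xi(x_0)$ lie behind different sides of $\Pi$. The line joining them in the dual tree passes through $\Pi$. Project this line to the line formed by the tiles at $q$. We find that $s_q$ lies between $w_q(x_0)$ and $w_q(gx_0)$, up to an error of $1$. These two numbers differ boundedly by the first claim.
\end{proof}

\subsection{Growth of the thick part}

\begin{lem}\label{lem:growth}
If $x\in\cN/G$ is thick, then $\sum_\beta e^{-\frac34\dist(x,\beta)}\leq C$, where $\beta$ runs over all blocks and tubes of $M$.
\end{lem}
\begin{proof}
Every tube is entered through a block, and each block borders boundedly many tubes. So it suffices to sum over internal blocks.

Form the graph whose vertices are the blocks and whose edges are the gluings. Its degree is bounded. We claim that balls of radius $r\geq1$ have at most $Cr^{d-1}$ vertices. Take a geodesic spanning tree of the ball. By (M3), each cut of the linear order is crossed by at most $d-1$ of its edges. Delete the paths from the root to the first and last vertices. There remain at most $Cr$ subtrees, in each of which every cut is crossed by at most $d-2$ edges. The claim follows by induction.

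Call a maximal geodesic segment in a thin tube an \emph{excursion}. The ends of an excursion of length $\ell$ are joined on the boundary of the tube by a path of length at most $Ce^{\ell/2}$. By (M1), an excursion of length at most $\ell$ from a given block can therefore end in at most $Ce^{\ell/2}$ blocks, and these lie within graph distance $Ce^{\ell/2}$.

Put $N=24d$ and $\ell_{i+1}=12d\,\ell_i$, with $\ell_1$ large. For each internal block $\beta$, choose a geodesic in $\cN/G$ from $x$ to within bounded distance of $\beta$, of length $t=\dist(x,\beta)+O(1)$. For some $i\leq N$, its excursions with length in $[\ell_i,\ell_{i+1})$ have total length at most $t/N$. Cut the geodesic into excursions of length at least $\ell_i$ and the \emph{stretches} between them. Give each part of length $\ell$ the weight $e^{-2\ell/3}$. Give an excursion with $\ell<\ell_{i+1}$ the additional factor $e^{-N\ell/12}$. The product of the weights is at least $e^{-3t/4}$.

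A stretch of length at most $\ell$ moves a graph distance at most $Ce^{\ell_i/2}(1+\ell)$. So the blocks that can be reached from a given block by one stretch have total weight at most $Ce^{d\ell_i}$. Those that can be reached by one excursion have total weight at most
$$
C\big(e^{-N\ell_i/12}+e^{-\ell_{i+1}/6}\big)\leq Ce^{-2d\ell_i}.
$$
For $\ell_1$ large, the product of these two bounds is less than $1/2$. Summing over the number of excursions, and then over $i$, proves the lemma.
\end{proof}

\subsection{Bounded winding}

\begin{theorem}\label{thm:winding}
If a geodesic segment in $\cN$ is disjoint from $\bH_q$, then the oscillation of $w_q$ along it is bounded.
\end{theorem}
\begin{proof}
Let $a$ be a side of a tile ending at $q$, and let $t_a$ be the value of $\pi_q$ on $a$. Since $a$ projects to a simple arc, it crosses lifted gluing pairs of pants along seams. Call these seams \emph{markers}. A \emph{piece} is either a marker, or a lifted tube other than $\bH_q$ whose leaf meets $\overline a$. Every marker ends on such a tube, and every such tube meets a marker. Thus $w_q=t_a+O(1)$ at bounded distance from any piece.

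\smallskip\noindent\textbf{Step I: Climbing along $a$.}
We join any piece to $\bH_q$ by a chain of pieces, consecutive ones at bounded distance, in which each block and tube of $M$ is used boundedly often. A marker counts as a use of the block above it.

Start from a marker at the bottom of a lifted internal block with base $\widetilde Y$. Give $Y$ the standard hyperbolic metric with geodesic boundary. Straighten $a\cap\widetilde Y$ to a geodesic $\widehat a$ orthogonal to the boundary. Some point of $\widehat a$ is at bounded distance from the marker. This point lies in a lifted upper pair of pants $W$. The segment $\widehat a\cap W$ stays at bounded distance from the union of the marker in $W$ and the two cuffs that it joins. It does not run along a cuff in $\partial\widetilde Y$, because it meets such a cuff orthogonally. So we reach the marker in $W$ either directly or through a lift of the upper trench crossed by $a$.

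Repeating this, we arrive at the top block without using any block or upper trench twice. There $a$ crosses boundedly many curves of the pants decomposition, since that decomposition has bounded length on $X$. We follow the corresponding markers and tubes to $\bH_q$.

\smallskip\noindent\textbf{Step II: Projecting to the horoball.}
Let $y\in\cN-\bH_q$ be at bounded distance from a piece. Take a chain as in Step I, ending at bounded distance from a point $y'\in\cN\cap\partial\bH_q$. Let $u$ be the first point of $[y,y']$ on $\partial\bH_q$. It is thick, and it is at bounded distance from the nearest point projection of $y$ to $\bH_q$.

Let $\varrho$ be the distance from $u$ to the chain. A bounded neighborhood of a piece at distance $t$ from $u$ subtends an angle $O(e^{-t})$ at $u$. These neighborhoods form a connected set containing $y$ and $y'$, and $u$ lies between $y$ and $y'$. By Lemma~\ref{lem:growth},
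$$
1\leq C\sum_{\text{pieces}}e^{-t}\leq Ce^{-\varrho/4}\sum_{\text{pieces}}e^{-3t/4}\leq Ce^{-\varrho/4}.
$$
So $\varrho$ is bounded, and $w_q(u)=t_a+O(1)$.

\smallskip\noindent\textbf{Step III: Conclusion.}
Suppose that $w_q$ takes values below $t_a-1$ and above $t_a+1$ on the given segment. By $(\dagger)$, a chain of links avoiding $\bH_q$ follows the segment at bounded distance. Either $\overline a$ meets a leaf of this chain, or $a$ separates the two ends of a seam of the chain. In the second case a marker crosses that seam. In both cases some point $y$ of the segment is at bounded distance from a piece, and Step II applies.

The projection of the whole segment to $\bH_q$ has bounded diameter. By Lemma~\ref{lem:lip}, all the values $t_a$ that arise are therefore within a bounded distance of each other. Since the numbers $t_a$ are $1$-dense in $\R$, the theorem follows.
\end{proof}

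\section{A priori bounds for zipping}\label{sec:zip}

We continue with $G\in\cB$. The horodisks $H_q(L)=\{\im\zeta_q>L\}\subset\Omega_G$ are pairwise disjoint for $L\geq1$. Let $z_q$ be the M\"obius coordinate in which $T_q$ is $z\mapsto z+1$ and $z_q-\zeta_q\to0$ at $q$. By Koebe's theorems, $z_q-\zeta_q=O(e^{-2\pi\im\zeta_q})$ on $H_q(1)$, and $\im z_q\leq1$ on $\Lambda_G$. So $\im z_q\leq1+2t$ at points $(z_q,t)\in\cN$. It follows that, for $L\geq L(b)$,
\begin{equation}\label{eq:small}
\diam_{d_x}H_q(L/2)\leq C(b)/L\quad\text{if $x\in\cN$ has depth at most $b$ in $\bH_q$.}
\end{equation}
Here points outside $\bH_q$ have depth $0$.

\subsection{Partial zipping}
Fix $0\leq k<1$ and a large $L$. Given real \emph{centers} $c=(c_q)$, put $\tau_q=c_q+iL$ and define
$$
\mu=k\,\frac{\zeta_q-\tau_q}{\overline{\zeta_q-\tau_q}}\,\frac{d\overline{\zeta_q}}{d\zeta_q}\quad\text{on }H_q(L),\qquad \mu=0\quad\text{elsewhere.}
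$$
We allow a center to be undefined, and then $\mu=0$ on that horodisk. Let $\Theta[c]$ be a quasiconformal map with Beltrami coefficient $\mu$. Conformally, it compresses the angle of $H_q(L)$ at $\tau_q$ by the factor $(1-k)/(1+k)$.

\begin{lem}\label{lem:shear}
Suppose that $|c_q-c'_q|\leq b$ for all $q$ in a set $\mathcal Q$. There is a quasiconformal map $\psi$ of $\CC$, preserving $H_q(L/2)$ for $q\in\mathcal Q$ and equal to the identity elsewhere, such that $\Theta[c']\circ\psi\circ\Theta[c]^{-1}$ has dilatation at most $(1+2b/L)^2$ off the images of the $H_q(L)$ with $q\notin\mathcal Q$. This map is conformal off the images of those $H_q(L/2)$ with $c_q\neq c'_q$.
\end{lem}
\begin{proof}
In the coordinate $\zeta_q$, let $\psi$ translate $H_q(L)$ by $c'_q-c_q$, and interpolate by a linear shear on the strip $L/2<\im\zeta_q<L$.
\end{proof}

For $x\in\cN$, let $\Theta_x$ be the map with centers $w_q(x)$. The center at $p$ is undefined when $x\in\bH_p$. Up to M\"obius maps, $\Theta_{gx}\circ g=\Theta_x$ for $g\in G$. Let $\cF_x^\delta$ be the family of curves of $d_x$-diameter at least $\delta$. When one horodisk has to be avoided, we use the following observation: a curve of diameter $r$ has a subcurve of diameter $r/3$ that misses any given set of diameter less than $r/20$.

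\subsection{The bounds}

\begin{theorem}\label{thm:apriori}
For each $\delta>0$ there are $L(\delta)$ and $C(\delta)$ such that the following hold for all $G\in\cB$, $k<1$, $L\geq L(\delta)$ and $x\in\cN$.
\begin{enumerate}[\upshape(1)]
\item If $x$ is thick, then $\Theta_x$, suitably normalized, is $\delta$-close to the identity in the metric $d_x$.
\item $\Mod\Theta_x(\cF_x^\delta)\leq C(\delta)$.
\end{enumerate}
\end{theorem}

The proof uses the following elementary fact.

\begin{lem}\label{lem:affine}
A discrete M\"obius group whose injectivity radius is bounded above on $\Hyp^3$ preserves no nonzero constant Beltrami coefficient on $\C$.
\end{lem}
\begin{proof}
Otherwise its elements have real derivative, so they are affine. A discrete affine group is elementary and has unbounded injectivity radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
Fix a small absolute constant $\delta_0$, and put
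$$
m(G,k,L)=\sup_{x\in\cN}\Mod\Theta_x(\cF_x^{\delta_0}).
$$

\noindent\textbf{Step I: If $m(G,k,L)\leq m_0$, then (1) holds for $L\geq L(m_0,\delta)$.}
Suppose that this fails for $G_n$, $k_n$, thick points $x_n$, and $L_n\to\infty$. Conjugate so that $x_n$ is the center of the ball model, and normalize $\Theta_n=\Theta_{x_n}$ to fix three given points. Pass to a subsequence so that $G_n\to G_\infty$ geometrically and $\Lambda_{G_n}\to\Lambda_\infty$.

Fix a small $r>0$. We claim that, for large $n$ and all $z$, the annulus
\begin{equation}\label{eq:ring}
\Theta_n\big(\D(z,2r)-\overline{\D(z,r)}\big)\quad\text{has modulus at least $c(m_0)>0$.}
\end{equation}
If $\D(z,3r)$ misses $\Lambda_{G_n}$, then $\Theta_n$ is conformal on $\D(z,2r)$ by \eqref{eq:small}. Otherwise, take a limit point in $\D(z,3r)$, and let $y\in\cN$ be the point at distance $\log(1/r)$ from $x_n$ on the ray towards it. By Lemma~\ref{lem:lip}, the centers of $\Theta_n$ and $\Theta_y$ differ by at most $C(r)$, except at a cusp $p$ with $y\in\bH_p$. All horodisks have diameter $O(1/L_n)$. So every curve crossing the annulus has a subcurve that avoids $H_p(L_n)$ and whose image under the shear of Lemma~\ref{lem:shear} lies in $\cF_y^{\delta_0}$. The images of the crossing curves thus have modulus at most $2m_0$. This proves \eqref{eq:ring}.

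Nesting these annuli shows that a subsequence of $\Theta_n$ converges uniformly to a continuous map $\Theta$. It is injective. Indeed, suppose that a fiber had more than one point, and let $z$ be a boundary point of that fiber. For small $r$, the sets $\Theta(\overline{\D(z,r)})$ and $\Theta(\CC-\D(z,2r))$ would be intersecting nondegenerate continua, contrary to \eqref{eq:ring}.

By \eqref{eq:ring} again, $\diam\Theta(\D(z,r))\leq C(m_0)\varrho$, where $\varrho$ is the distance from $\Theta(z)$ to $\Theta(\partial\D(z,2r))$. Apply Theorem~\ref{thm:N} to the sets $\D(z,r)\cup\Theta^{-1}(\D(\Theta(z),\varrho))$. It shows that $\Theta$ is quasiconformal. By \eqref{eq:small}, its Beltrami coefficient $\nu$ vanishes off $\Lambda_\infty$.

Let $g=\lim g_n\in G_\infty$. By Lemma~\ref{lem:lip}, the centers of $\Theta_{x_n}$ and $\Theta_{g_nx_n}$ differ by a bounded amount. Lemma~\ref{lem:shear} gives maps $\psi_n\to\mathrm{id}$ such that the dilatation of $\Theta_n\circ\psi_n\circ g_n\circ\Theta_n^{-1}$ tends to $1$. Hence $\nu$ is $G_\infty$-invariant.

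Suppose that $\nu\neq0$. Choose a point $z$ of approximate continuity with $\nu(z)\neq0$ that is fixed by no nontrivial element of $G_\infty$. The ray to $z$ leaves the Margulis thin part of $G_\infty$ at arbitrarily late times. Rescale at those times and take a geometric limit. The limit group is discrete and preserves a nonzero constant coefficient. The rescaled sets $\Lambda_\infty$ converge to $\CC$, so by \eqref{eq:inj} its injectivity radius is bounded above everywhere. This contradicts Lemma~\ref{lem:affine}. So $\Theta$ is the identity, contrary to the choice of the sequence.

\smallskip\noindent\textbf{Step II: (1) implies (2).}
More precisely, assume that (1) holds at all thick points with a small multiple of $\delta$ in place of $\delta$, and that $L$ is large in terms of $\delta$. We prove (2) with a constant depending only on $\delta$.

This is clear if $x$ is thick, so let $x$ lie in a thin component $U$. Write $(z,t)$ for the point at distance $\log(1/t)$ from $x$ in the direction of $z\in\CC$, and use the metric $d_x$. Put
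$$
r(z)=\inf\{t+d_x(z,z'):(z',t)\in U\cap\cN\}.
$$
This function is $1$-Lipschitz and vanishes at no more than two points. When $r(z)>0$, the point $(z,r(z))$ is at bounded distance from some $y\in U\cap\cN$. Cover $\{r>0\}$ by disks $D_i=\D(z_i,r_i)$ with $r_i=\delta r(z_i)/100$, so that the doubled disks $2D_i$ have bounded overlap.

We claim that the images under $\Theta_x$ of the curves crossing $2D_i-D_i$ have modulus at most $C(\delta)$. Let $y$ be the point associated with $z_i$.

Suppose first that $\D(z_i,r(z_i)/4)$ misses $\Lambda_G$. Apply \eqref{eq:small} at $y$. It shows that $2D_i$ misses every horodisk whose center is defined, so $\Theta_x$ is conformal on $2D_i$.

Suppose instead that this disk contains a limit point $z'$. Then $(z',r(z_i)/2)\in\cN-U$. The segment from $y$ to this point has bounded length and contains a thick point $y'\in\partial U$. By Lemma~\ref{lem:lip}, the centers of $\Theta_x$ and $\Theta_{y'}$ differ boundedly, except at $p$ if $U=\bH_p$. The crossing curves have $d_{y'}$-diameter at least $\delta/C$. The claim follows from (1) at $y'$, together with \eqref{eq:small} and Lemma~\ref{lem:shear}.

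Choose admissible metrics $\rho_i$ for these families, supported on $\Theta_x(2D_i)$ and of area at most $C(\delta)$. The metric $\rho=\sum r_i\rho_i$ has area at most $C(\delta)\sum r_i^2\leq C(\delta)$. A curve $\gamma\in\cF_x^\delta$ crosses $2D_i-D_i$ whenever it meets $D_i$. So $\Theta_x(\gamma)$ has $\rho$-length at least $\sum_{D_i\cap\gamma\neq\emptyset}r_i\geq\delta/2$. This proves (2).

\smallskip\noindent\textbf{Step III: Continuity in $k$.}
Let $m_1\geq4\pi/\delta_0^2$ be the constant given by Step II for $\delta_0$. By Steps I and II there is $L_0$ such that, for $L\geq L_0$,
$$
m(G,k,L)\leq2m_1\quad\Longrightarrow\quad m(G,k,L)\leq m_1.
$$
The function $k\mapsto m(G,k,L)$ is continuous, since a small change of $k$ changes every $\Theta_x$ by a map of dilatation near $1$. At $k=0$ it is at most $m_1$. Hence it is at most $m_1$ for all $k<1$. Steps I and II now give the theorem for every $\delta$.
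\end{proof}

\section{Boundary correspondences as matings}\label{sec:matings}

From now on $\Theta$ denotes $\Theta[s]$, where $s=(s_q)$ is the system of centers defined in \S\ref{sec:winding}. We normalize it by $\Theta(z)=z+O(1/z)$ at $\infty$. We first transfer the a priori bounds to $\Theta$, then let $k\to1$, and finally let the group go to the boundary.

\subsection{Estimates at the limit set}
For $x\in\cN$, choose a M\"obius coordinate $v$ in which $x=(0,1)$ and $x_0$ lies vertically above $x$. Put $D_x(t)=\{|v|<t\}$. If $x$ is far enough from $x_0$ in terms of $\lambda$, then
\begin{equation}\label{eq:centers}
|s_q-w_q(x)|\leq C(\lambda)\qquad\text{whenever }|v(q)|\leq\lambda\text{ and }x\notin\bH_q.
\end{equation}
Indeed, such a horoball $\bH_q$ has Euclidean diameter at most $1+\lambda^2$. Apply Theorem~\ref{thm:winding} to the part of $[x_0,x]$ above that height, and Lemma~\ref{lem:lip} to the rest.

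\begin{lem}\label{lem:transfer}
Let $G\in\cB$ and $k<1$. Let $x\in\cN$ have depth at most $b$ in every $\bH_q$, and let $x$ be far enough from $x_0$.
\begin{enumerate}[\upshape(1)]
\item If $L\geq L(b,\lambda,\delta)$, then the curves in $D_x(\lambda)$ of $v$-diameter at least $\delta$ have $\Theta$-images of modulus at most $C(b,\lambda,\delta)$.
\item If $x$ is thick and $L\geq L(\lambda,\delta)$, then $\Theta$, followed by a suitable affine map, is $\delta$-close to $v$ on $D_x(\lambda)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:centers} and Lemma~\ref{lem:shear}, on $D_x(\lambda)$ we have $\Theta=J\circ\Theta_x\circ\psi$. Here $\psi$ moves points by $O(1/L)$, and $J$ has dilatation $1+O(1/L)$ off the image of at most one horodisk. That horodisk is small by \eqref{eq:small}, and there is none if $x$ is thick. Part (1) now follows from Theorem~\ref{thm:apriori}(2). For (2), apply Theorem~\ref{thm:apriori}(1) on a much larger disk, and use that an injective entire function is affine.
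\end{proof}

Now let $G_n\in\cB$ converge to $G\in\overline{\cB}$, not necessarily strongly, and write $\Theta_n$ for the map $\Theta$ of $G_n$. Let $z\in\Lambda_G$. A point $x$ on the ray $[x_0,z)$ is \emph{$b$-good} if it has depth at most $b$ in all the horoballs $\bH_q$ of $G$. Unless $z$ is a cusp of $\Gamma$, there are $0$-good points arbitrarily close to $z$.

A $b$-good point $x$ satisfies the hypothesis of Lemma~\ref{lem:transfer} for $G_n$ when $n$ is large, with depth at most $\max(b,b_0)+2$. To see this, note first that $x\in\cN(G_n)$, since $\Lambda_G\subset\liminf\Lambda_{G_n}$. By \eqref{eq:inj}, some fixed $g\neq1$ moves $x$ at most $b_0+1$ in all $G_n$ with $n$ large. If $x$ has depth greater than $b_0+1$ in $\bH_q(G_n)$, then $g$ fixes $q$. For this single cusp, $\bH_q(G_n)\to\bH_q(G)$.

Apply Lemma~\ref{lem:transfer}(1) to the curves crossing a round annulus about $z$, and to the curves separating its ends. For $\kappa\geq1$, $L\geq L(b,\kappa)$ and large $n$, we obtain the following, uniformly in $k$. The images of $D_x(2)-D_x(1)$ and $D_x(1/\kappa)-D_x(1/2\kappa)$ have modulus bounded below. The image of $D_x(2)-D_x(1/2\kappa)$ has modulus bounded above. The first and third of these bounds give $\diam\Theta_n(D_x(1))\leq C\diam\Theta_n(D_x(1/2\kappa))$. With the second we get
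\begin{equation}\label{eq:ecc}
\diam\Theta_n(D_x(1))\leq C(b,\kappa)\,\dist\big(\Theta_n(z),\,\Theta_n(\CC-D_x(1/\kappa))\big).
\end{equation}

\begin{prop}\label{prop:equi}
Fix a large $L$. For every $z\in\Lambda_G$, every neighborhood $V$ of $z$ and every $\epsilon>0$, there is a neighborhood $V'$ of $z$ such that, for all large $n$ and all $k<1$,
$$
\diam\Theta_n(V')\leq\epsilon\,\dist\big(\Theta_n(V'),\Theta_n(\CC-V)\big).
$$
\end{prop}
\begin{proof}
It suffices to find an annulus about $z$ in $V$ whose images have arbitrarily large modulus. If $z$ is not a cusp, nest the annuli $D_x(2)-D_x(1)$ for many $0$-good points $x$.

Let $z$ be a cusp $p$. The coordinates $z_p$ for $G_n$ converge to that for $G$. For $G_n$, the map $\Theta^\circ=\Theta_x$ is the same for all $x\in\cN\cap\bH_p$. Its centers are $\pi_q(p)$ for $q\neq p$, so its Beltrami coefficient is $T_p$-invariant. We may thus assume that $\Theta^\circ$ commutes with $z_p\mapsto z_p+1$. Apply Theorem~\ref{thm:apriori}(2) along a vertical geodesic in the convex hull. For $t_0$ large, the annulus $\{t_0<|z_p|<t_1\}$ has $\Theta^\circ$-image of modulus at least $c\log(t_1/t_0)-C$.

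The map $\Theta^\circ$ is conformal on $H_p(1)$. By Koebe's theorem it differs there from $\zeta_p$ by a constant plus $O(e^{-2\pi\im\zeta_p})$. After composing with a uniformly quasiconformal map, we may assume that $\Theta^\circ=\zeta_p$ on $H_p(L)$. If $t_0$ is large, the image annulus surrounds $\tau_p=s_p+iL$. It therefore contains a round annulus about $\tau_p$ whose modulus tends to infinity with $t_1$. Compressing the angle of $H_p(L)$ at $\tau_p$ only increases the modulus of such an annulus.

It remains to move the other centers from $\pi_q(p)$ to $s_q$. These differ by at most $1$, except for finitely many $q$ determined by the path from $\Pi$ to the tiles at $p$. By Lemma~\ref{lem:shear} and \eqref{eq:small}, the change has bounded dilatation and moves points a bounded $z_p$-distance, with bounds depending only on $p$.
\end{proof}

By the normalization at $\infty$, the distance in Proposition~\ref{prop:equi} is bounded when $V$ is small. So the maps $\Theta_n$ are asymptotically equicontinuous at each point of $\Lambda_G$. Moreover, if a limit is nonconstant near $z\in\Lambda_G$, then it identifies $z$ with no other point.

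\subsection{The zipped disk}
Put $\tau_q=s_q+iL$. Let $Z$ be obtained from $\D^*$ by collapsing each semicircle $\{|\zeta_q-\tau_q|=r\}\cap\overline{H_q(L)}$ to a point. It is a Riemann surface. Along the slit coming from $H_q(L)$, a local coordinate is $(\zeta_q-\tau_q)^2$, evaluated below the horodisk.

\begin{lem}\label{lem:Z}
There is a continuous map $\fp:\overline{\D^*}\to\overline{\D^*}$ that fixes $\infty$, equals $h$ on the circle, and induces a quasiconformal homeomorphism $Z\to\D^*$.
\end{lem}
\begin{proof}
The \emph{generation} of a tile is its distance from $\Pi$ in the dual tree. At a cusp $q$, the generation increases by one with each step away from the strip centered at $s_q$. So the fold glues each tile to the tile of the same generation on the opposite side. The truncated tiles of generation $n\geq1$ therefore form a closed annulus $Z_n\subset Z$.

The map $A$ lowers generations by one and respects the folds. This holds also at a vertex of $\Pi$, where it acts on the two sides by opposite translations of equal length. Thus $A$ induces holomorphic coverings $Z_{n+1}\to Z_n$ of degree $2d-1$.

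Map $Z_1$ quasiconformally onto a fundamental annulus of $B$ near the circle, equivariantly on the boundary. Lift by the dynamics to all $Z_n$, and extend over the remaining disk. Since $B$ is expanding near the circle, the images of the regions behind sides of generation $n$ have diameters tending to $0$. So the map extends continuously to the circle, where it conjugates $A$ to $B$. A suitable choice of twisting on $Z_1$ makes it fix $1$.
\end{proof}

\begin{prop}\label{prop:zip}
Fix a large $L$, and let $G\in\cB$. Along a sequence $k\to1$, the maps $\Theta$ converge uniformly to a map $\Theta_G$. There is a quasiconformal map $Q_G$, with dilatation depending only on $L$ and $P$, such that $\Xi_G=Q_G\circ\Theta_G$ satisfies
$$
\Xi_G=\Phi_G\ \text{ on }K_G,\qquad \Xi_G=\phi\circ\fp\circ f^{-1}\ \text{ on }\Omega_G.
$$
\end{prop}
\begin{proof}
Near $H_q(L)$, a conformal chart for $\mu$ is obtained by compressing the angle of $H_q(L)$ at $\tau_q$ and then taking the power that restores the total angle $2\pi$. As $k\to1$, these charts converge to the chart of $Z$. By the theorems of Montel and Hurwitz, a subsequence converges on $\Omega_G$ to a map that induces a conformal embedding of $Z$. We may also assume convergence on $\Int K_G$.

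Apply Proposition~\ref{prop:equi} to the constant sequence $G$. The convergence is then uniform, and each point of $\Lambda_G$ is alone in its fiber. So $\Theta_G(\Lambda_G)$ is a Jordan curve whose two sides are conformal images of $Z$ and $\Int K_G$. Deform the first side by the map of Lemma~\ref{lem:Z}. The resulting curve has the same welding as $\Lambda_{\fC_G}$. Since $\Lambda_{\fC_G}$ is conformally removable, the two weldings differ by a M\"obius map.
\end{proof}

For fixed $L$ and $P$, the maps $Q_G$ fix $\infty$ and form a compact family. Hence \eqref{eq:ecc} and Proposition~\ref{prop:equi} hold for $\Xi_{G_n}$ in place of $\Theta_n$, with constants now depending also on $L$ and $P$.

\subsection{Passing to the boundary}

\begin{theorem}\label{thm:exist}
Let $G_n\in\cB$, and suppose that $G_n\to G$ and $\fC_{G_n}\to\fC$. Then $\fC$ is a mating of $P$ with a group $G'=\omega G\omega^{-1}\in\overline{\cB}$, where $\omega$ is quasiconformal with Beltrami coefficient supported on $\Int K_G$. If the convergence is strong, then $G'=G$.
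\end{theorem}
\begin{proof}
Write $\Xi_n=\Xi_{G_n}$.

\smallskip\noindent\textbf{Step I: The limit set.}
On $\Omega_G$, the maps $\Xi_n$ converge locally uniformly to $\Xi=\phi\circ\fp\circ f^{-1}$. By Proposition~\ref{prop:equi}, $\Xi$ extends continuously to $\overline{\Omega_G}$, and $\Xi_n(z_n)\to\Xi(z)$ whenever $z_n\to z\in\Lambda_G$. The same proposition shows that each point of $\Lambda_G$ is alone in its fiber. So $\Xi$ restricts to a homeomorphism $\Lambda_G\to\Lambda_\fC$.

By (K2), the map $\phi\circ\fp=\Xi\circ f$ is continuous on the closed disk. Since $\fp$ is a quotient map, $\phi$ is continuous there too, and $\phi\circ h=\Xi\circ f$ on the circle. In particular, $\Xi|_{\Lambda_G}$ does not depend on $L$.

Extend $h$ to a homeomorphism of the disk. This extends $\Xi|_{\Lambda_G}$ to an orientation-preserving homeomorphism $\overline{\Omega_G}\to\overline\Delta$. The complementary components of these two sets are Jordan domains. So the components $U$ of $\Int K_G$ correspond bijectively to the components $U'$ of $\Int K_\fC$, with $\partial U'=\Xi(\partial U)$.

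\smallskip\noindent\textbf{Step II: The branches.}
Choose a finite tree $E\subset\overline{\D^*}$ that contains the critical values of $B$ and meets the circle exactly at the points $h(p)$, for the vertices $p$ of $\Pi$. Let it end along the slits $\fp(H_p(L))$. Since $f_n\to f$ uniformly on these closed horodisks, Step I shows that $\phi_n\to\phi$ uniformly on $E$. The set $\phi(E)$ is a tree, because the points $\Xi(p)$ are distinct.

The domain $\CC-\phi_n(E)$ is simply connected and contains no critical value of $R_n$. So $R_n\eta R_n^{-1}$ has $2d$ holomorphic branches on it. On $K_{\fC_{G_n}}$ minus the vertices, these are the maps $\Xi_ng\Xi_n^{-1}$ with $g\in\mathscr G$. They converge to the $2d$ branches $\widehat g$ of $R\eta R^{-1}$ on $\CC-\phi(E)$. Being algebraic, the maps $\widehat g$ extend continuously to the points $\Xi(p)$. By Step I,
$$
\widehat g\circ\Xi=\Xi\circ g\quad\text{on }\Lambda_G.
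$$
By the argument principle, $\widehat g$ maps each $U'$ conformally onto $(gU)'$. So the maps $\widehat g$ generate an action of $\Gamma$ on $K_\fC$.

\smallskip\noindent\textbf{Step III: The interior.}
Uniformize $U$ and $U'$. The map $\Xi|_{\partial U}$ becomes a circle homeomorphism conjugating a torsion-free lattice to a group of M\"obius maps. That group is discrete, finitely generated and of the first kind, so it is a lattice. The conjugacy therefore extends to an equivariant quasiconformal map $U\to U'$.

Do this for one component in each of the finitely many orbits, and extend equivariantly. The diameters of the components tend to zero, so we obtain a homeomorphism $\Psi:K_G\to K_\fC$. Let $\omega(z)=z+O(1/z)$ have the Beltrami coefficient of $\Psi$ on $\Int K_G$, and zero elsewhere. Then $\Phi=\Psi\circ\omega^{-1}$ exhibits $\fC$ as a mating with $G'=\omega G\omega^{-1}$.

Finally, suppose that the convergence is strong. By (K1), each compact subset of $\Int K_G$ lies in the domain of conformality of $\Xi_n$ for large $n$. A limit of these maps is holomorphic on each $U$. By Proposition~\ref{prop:equi}, it has boundary values $\Xi$. So it maps $U$ conformally onto $U'$, and we may take $\omega=\mathrm{id}$. In this case $\Xi_n$ converges uniformly on $\CC$.
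\end{proof}

\section{Rigidity}\label{sec:rigidity}

We now show that a boundary correspondence is determined by its group. We first exclude invariant line fields, and then construct a quasiconformal conjugacy.

\subsection{Invariant line fields}

\begin{prop}\label{prop:nilf}
Suppose that $G_n\to G$ strongly and $\fC_{G_n}\to\fC$. Then $\Lambda_\fC$ supports no nonzero Beltrami coefficient invariant under the maps $\widehat g$.
\end{prop}
\begin{proof}
After passing to a subsequence, for each large integer $L$ we have uniform limits $\Theta^L=\lim\Theta_{G_n}$ and $Q^L=\lim Q_{G_n}$. Put $\Lambda^L=\Theta^L(\Lambda_G)$.

For $g\in\Gamma$, the centers $s$ and their translate $g_*s$ differ at only finitely many cusps. Lemma~\ref{lem:shear} gives, in the limit, a quasiconformal map $g_L$ of $\CC$ with $g_L\circ\Theta^L=\Theta^L\circ g$ on $\Lambda_G$. It is conformal near $\Lambda^L$, except at finitely many points.

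It suffices to find one $L$ for which $\Lambda^L$ supports no nonzero coefficient invariant under the maps $g_L$. Indeed, let $\nu$ be an invariant coefficient on $\Lambda_\fC$, integrated by a map $J$. The coefficients of $Q^L$ and $J\circ Q^L$ are both invariant on $\Lambda^L$. So both vanish there, and then $\nu=0$.

Suppose instead that each $\Lambda^L$ supports an invariant coefficient $\nu_L$, of modulus $1/2$ where it is nonzero. Choose a point $\Theta^L(z)$ of approximate continuity at which $\nu_L\neq0$, with $z$ fixed by no nontrivial element of $G$. Choose $x$ very far along the ray to $z$, outside the Margulis thin part of $G$. By strong convergence, $x$ is thick for $G_n$ when $n$ is large. We work in the coordinate $v$ attached to $x$, and let $L\to\infty$.

By Lemma~\ref{lem:transfer}(2), after affine rescaling the maps $\Theta^L$ converge to the identity, locally uniformly on $\C$. If each $x$ is chosen far enough, the rescaled coefficients converge in measure, along a subsequence, to a nonzero constant. In particular, the sets $\Lambda_G$ converge to $\CC$ in these coordinates. By \eqref{eq:inj}, the corresponding conjugates of $G$ subconverge to a discrete group $G_\infty$ whose injectivity radius is bounded above everywhere.

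Let $g_\infty\in G_\infty$ be the limit of elements $g=g(L)$. Take a disk $D$ such that $D$ and $g_\infty(D)$ are relatively compact in $\C$. For cusps $q$ near $g_\infty(D)$, estimate \eqref{eq:centers} and Lemma~\ref{lem:lip}, applied to $G_n$, give
$$
s_q=w_q(x)+O(1)=w_q(gx)+O(1)=(g_*s)_q+O(1),
$$
uniformly in $L$. So on $D$ the rescaled maps $g_L$ converge to $g_\infty$, and their dilatations tend to $1$. Their derivatives then converge in $L^2_{\mathrm{loc}}$. Hence $g_\infty$ preserves the constant coefficient, contradicting Lemma~\ref{lem:affine}.
\end{proof}

\subsection{Uniqueness of the mating}

\begin{theorem}\label{thm:unique}
Let $\fC$ and $G'$ be as in Theorem~\ref{thm:exist}. Suppose that $G'_n\in\cB$ converge strongly to $G'$ and that $\fC_{G'_n}\to\fC'$. Then $\fC=\fC'$.
\end{theorem}
\begin{proof}
Both correspondences are matings with $G'$, say through $\Phi$ and $\Phi'$. By Definition~\ref{def:mating}(i), the maps $\phi'\circ\phi^{-1}$ and $\Phi'\circ\Phi^{-1}$ fit together to a homeomorphism $\varphi$ of $\CC$. It is conformal off $\Lambda_\fC$. On $\Lambda_G$ we have $\varphi\circ\Xi=\Xi'\circ\omega$, where $\Xi$ and $\Xi'$ are the limits from Step I of Theorem~\ref{thm:exist}.

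Let $z\in\Lambda_G$ not be a cusp of $\Gamma$, and put $u=\Xi(z)$ and $u'=\varphi(u)$. Take a $0$-good point $x$ far along the ray to $z$. Since $\omega$ is quasiconformal, there is a point $x'$ on the ray to $\omega(z)$ with
$$
D_{x'}(1/\kappa)\subset\omega(D_x(1))\subset D_{x'}(1).
$$
The map $\omega$ extends to an equivariant quasi-isometry of $\Hyp^3$. This extension sends $x$ to within bounded distance of $x'$, and it coarsely preserves the horoballs $\bH_q$. So $x'$ is $b$-good for $G'$. The constants $\kappa$ and $b$ do not depend on $z$ or $x$.

Fix $L\geq L(b,\kappa)$, and apply \eqref{eq:ecc} to both sequences. For $E=\Lambda_G\cap D_x(1)$, we obtain radii $\varrho,\varrho'>0$ with
\begin{gather*}
\Lambda_\fC\cap\D(u,\varrho)\subset\Xi(E)\subset\D(u,C\varrho),\\
\Lambda_{\fC'}\cap\D(u',\varrho')\subset\Xi'(\omega E)\subset\D(u',C\varrho').
\end{gather*}
The constant $C$ is independent of $z$ and $x$, and both radii tend to $0$ as $x\to z$. In particular, $\varphi(\Lambda_\fC\cap\D(u,\varrho))\subset\D(u',C\varrho')$.

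Let $y\in\D(u,c\varrho)-\Lambda_\fC$, where $c$ is a small absolute constant. Since $\Lambda_\fC$ is connected, Beurling's projection theorem shows that $\Lambda_\fC\cap\D(u,\varrho)$ has harmonic measure at least $1/2$ from $y$. By conformal invariance, $\Lambda_{\fC'}\cap\D(u',C\varrho')$ has harmonic measure at least $1/2$ from $\varphi(y)$. Beurling's theorem, applied again, gives $|\varphi(y)-u'|\leq C'\varrho'$. Together with the symmetric argument, this yields
$$
\varphi(\D(u,c\varrho))\subset\D(u',C'\varrho'),\qquad \varphi^{-1}(\D(u',c\varrho'))\subset\D(u,C'\varrho).
$$
So the set $\D(u,c\varrho)\cup\varphi^{-1}(\D(u',c\varrho'))$ and its image have eccentricity at most $C'/c$. There are only countably many cusps, so $\varphi$ is quasiconformal by Theorem~\ref{thm:N}.

The Beltrami coefficient of $\varphi^{-1}$ is supported on $\Lambda_{\fC'}$ and is invariant. It vanishes by Proposition~\ref{prop:nilf}. Thus $\varphi$ is M\"obius, and the normalization at $\infty$ gives $\phi=\phi'$.
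\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{A}]
By compactness of $\overline{\cB}$ and Theorem~\ref{thm:exist}, each $\fC\in\overline{\fB(P)}$ is a mating with some group. Two such groups are conjugate by a homeomorphism of $\CC$ that is conformal on the domain of discontinuity. By (K3) they are equal, so $\sigma_P$ is well defined.

Given $G'\in\overline{\cB}$, choose $G'_n\to G'$ strongly by (K1). By pre-compactness of $\fB(P)$, we may assume that $\fC_{G'_n}\to\fC'$. Then $\sigma_P(\fC')=G'$ by Theorem~\ref{thm:exist}. By Theorem~\ref{thm:unique}, $\fC'$ is the only preimage of $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The set $\Lambda_\fC$ is a continuous image of the circle. So it is locally connected, and so is its preimage under the branched covering $R$.

An invariant line field on the limit set is preserved by $\eta$ and by the local deck transformations of $R$ \cite[\S5.2]{LMM25}. It therefore descends to a line field on $\Lambda_\fC$ that is invariant under the maps $\widehat g$. By the proof of Theorem~\ref{A}, every $\fC$ arises from a strongly convergent sequence. So Proposition~\ref{prop:nilf} applies.
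\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\fC_n\to\fC$ and $\sigma_P(\fC_n)\to G$. Approximate each $\sigma_P(\fC_n)$ strongly and pass to a diagonal sequence. In this way we may assume that all $\sigma_P(\fC_n)$ lie in $\cB$. By Theorem~\ref{thm:exist}, $\sigma_P(\fC)$ is a quasiconformal deformation of $G$ supported on $\Int K_G$.

If either group is quasi-Fuchsian, the convergence is strong and $\sigma_P(\fC)=G$. If either is totally degenerate or a maximal cusp, then $\Int K_G/G$ is empty or a union of thrice punctured spheres, and again $\sigma_P(\fC)=G$. Since both spaces are compact, the continuity assertions follow.

For $d=3$, every group in $\overline{\cB}$ is of one of these three types. Moreover, $\cB$ is also a Bers slice of a once punctured torus, by commensurability. Its boundary is thus a Jordan curve by Minsky's theorem \cite{Min99}.
\end{proof}

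\begin{proof}[Proof of Theorem~\ref{D}]
Let $G_n\to G$ strongly. The matings of $G_n$ with $P_1$ and $P_2$ converge to $\sigma_{P_1}^{-1}(G)$ and $\sigma_{P_2}^{-1}(G)$. By \cite[\S\S6, 8.2]{LMM25}, they are hybrid conjugate by uniformly quasiconformal maps, and a limit of these maps conjugates the limiting correspondences near their filled limit sets.

By Step III of Theorem~\ref{thm:exist}, each compact subset of the interior of the limiting filled limit set lies in the approximating filled limit sets for large $n$. So the limiting conjugacy is conformal on that interior. By Theorem~\ref{B}, it is also conformal almost everywhere on the limit set. Hence it is a hybrid conjugacy.
\end{proof}

\end{document}
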